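\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sG}{\mathsf G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rej}{rej}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\poly}{poly}

\title{Locally Testable Codes\\ with linear-time encoding and decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
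\maketitle

\begin{abstract}
Dinur, Evra, Livne, Lubotzky and Mozes, and independently Panteleev and Kalachev, constructed locally testable codes with constant rate, distance and locality. These codes are specified by parity checks and come with no fast encoder. Spielman's codes can be encoded and decoded in linear time, but come with no tester.

We construct codes with both sets of properties. For every rate $r<1$ and every large block length, we give explicit binary linear codes of constant distance that are testable with $O(1/(1-r))$ queries, encodable by circuits of linear size and logarithmic depth, and decodable in linear time. A randomized variant reaches every rate and distance below the Gilbert--Varshamov bound.

The construction runs Spielman's recursion on both sides of a left-right Cayley complex, over twisted group algebras that are also matrix algebras.
\end{abstract}

\section{Introduction}

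A code is locally testable if membership in it can be spot-checked. A randomized tester reads $q$ bits of a word, accepts every codeword, and rejects any other word with probability at least $\kappa$ times its relative distance from the code. We call $q$ the locality.

One motivation for this notion is algorithmic. Spielman \cite{Spi96} built good codes that can be encoded and decoded in linear time. In his thesis he considered running a tester before the decoder, so that a hopeless transmission is discarded at once (see \cite[Section 1]{DELLM}). No testable code of constant rate was then known. Dinur, Evra, Livne, Lubotzky and Mozes \cite[Theorem 1.1]{DELLM} removed this obstacle: for every $r<1$ they construct, in polynomial time, codes of rate $r$ with constant distance, locality and $\kappa$. Panteleev and Kalachev \cite{PK22} found such ``$c^3$-LTCs'' independently. Encoding these codes with a generator matrix takes quadratic time, and to our knowledge no $c^3$-LTC with a linear-time encoder was known.

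We show that local testability is compatible with linear-time encoding and decoding, at every rate.

\begin{theorem}\label{thm:main}
For every $0<r<1$ there are $\delta,\kappa>0$ and an algorithm that, given any sufficiently large $N$, constructs in time $\poly(N)$ a linear code $C_N\subseteq\F_2^N$ of rate at least $r$ and relative distance at least $\delta$, together with the following.
\begin{itemize}
\item A tester that reads $O(1/(1-r))$ bits, accepts every codeword, and rejects every word $z$ with probability at least $\kappa\cdot\dist(z,C_N)$.
\item An encoding circuit with $O_r(N)$ two-input XOR gates and depth $O_r(\log N)$.
\item A decoder that corrects any $\delta N/2$ errors in time $O_r(N)$.
\end{itemize}
\end{theorem}

The decoder runs on a unit-cost RAM with access to tables produced by the construction. The locality is optimal up to an absolute constant. Indeed, in a testable linear code of distance at least two, every coordinate lies in a dual codeword of weight at most $q$, so the rate is at most $1-1/q$. (The parity checks of \cite{DELLM} already have weight $O(1/(1-r))$.)

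Testing and fast encoding also extend to the whole Gilbert--Varshamov region. Let $h$ denote binary entropy.

\begin{theorem}\label{thm:gv}
Let $0<\delta<1/2$ and $0<r<1-h(\delta)$. There is a randomized polynomial-time construction of an infinite family of binary linear codes of rate at least $r$ that have distance at least $\delta$ with probability $1-o(1)$. They are locally testable with constant $q$ and $\kappa$, encodable in linear size and logarithmic depth, and decodable in linear time from some constant fraction of errors.
\end{theorem}

Two features of \cite{DELLM} are not retained. We do not show that $\delta$ and $\kappa$ in Theorem~\ref{thm:main} are polynomial in $1-r$, and our tester reads some positions much more often than others.

\subsection*{Spielman's recursion, in two directions}

Spielman's encoder computes a short syndrome $Ax$ of the message and encodes it recursively. Spot-checking this computation does not give a tester. If the stored syndrome differs from $Ax$ in one bit, then one check fails, yet the word may be far from the code.

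A left-right Cayley complex gives two commuting syndrome maps, $x\mapsto Ax$ and $x\mapsto xB$. If stored syndromes $s_A,s_B$ satisfy $s_AB=As_B$ \emph{exactly}, then any $x$ that nearly matches them is close to one that matches them exactly. The equation $s_AB=As_B$ involves less data, and we certify it in the same way. This leads to an array
\[ u_{j,l}=A_j\cdots A_1\,x\,B_1\cdots B_l \]
of geometrically shrinking words. Three further ideas turn the array into a code.

\paragraph{Matrix algebras.}
Each step compresses an index that the group leaves alone, namely the label of a generator. Supplying many such indices in advance would split the complex into many components, and an error confined to one of them would be missed. We use twisted group algebras that are themselves matrix algebras. Their row and column indices can be compressed, although the group permutes the group basis transitively.

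\paragraph{Levels.}
The compressed factors form an alphabet that grows as we go down the array. We group the steps into levels, and encode the symbols by tensor products of short LTCs. Level $m$ then loses a factor $2^{O(m)}$ in size and soundness, while its data shrinks by $2^{-m^{3/2}}$.

\paragraph{Repeated amplification.}
A tester must in effect give level $m$ weight $2^{O(m)}$, for all $m$ at once. Gap amplification achieves this. However, the bits it adds must be tested too, and they are more sensitive to deep errors than the amplified test is. So we amplify again, starting from a deeper level, and repeat. Each round of this process controls the bits added by the previous one.

\subsection*{Earlier work and techniques}

Since \cite{DELLM,PK22}, good LTCs have been built from lossless expanders \cite{LH22}, at all lengths \cite{KP25}, with three queries \cite{FL25}, with multiplication and symmetry \cite{GJ26b,Li26}, and in the quantum setting \cite{GJ26a}. On the other side, Spielman's codes have been extended to the Gilbert--Varshamov bound \cite{DI14} and to quantum codes \cite{WLZH26}, without testability.

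We borrow several tools. Lemma~\ref{lem:reduce} is the error reduction of expander codes \cite{Spi96,Zem01}. Lemma~\ref{lem:square} adapts the local correction argument of \cite{DELLM} to nonzero syndromes; statements of this kind also appear in \cite{PK22,LH22,DHLV23}. Testing tensor products goes back to \cite{BS06}, and changing an encoding one axis at a time is related to the code switching of \cite{RR20}. Lemma~\ref{lem:round} is Dinur's gap amplification \cite{Din07}, with an analysis modeled on \cite{RS07}. It was applied to linear codes by Meir \cite{Mei09}, and Viderman \cite{Vid13} studied the soundness of the added bits. Theorem~\ref{thm:gv} follows from Theorem~\ref{thm:main} by the method of \cite{GKORS18}. The new ingredients are the tower of Section~\ref{sec:tower} and the repeated amplification of Section~\ref{sec:main}.

\section{Preliminaries}

Write $\F=\F_4$. Alphabets are finite vector spaces of characteristic two, so signs play no role. We write $|y|$ for the fraction of nonzero entries of a word, and $\#X$ for the size of a set or list.

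\subsection{Expanders}

A symmetric random walk operator $M$ on a finite set is \emph{$\lambda$-expanding} if it has norm at most $\lambda$ on functions of mean zero. Norms are $L^2$ norms for the uniform probability measure. If $\phi$ is supported on a set of density at most $\nu$, its mean is at most $\sqrt\nu\,\|\phi\|$ in absolute value, so
\begin{equation}\label{eq:mix}
\|M\phi\|\le(\lambda+\sqrt\nu)\,\|\phi\| .
\end{equation}

Let $\Lambda=SL_3(\mathbb Z)$. Call a symmetric list of elements of $\Lambda$ $\lambda$-expanding if multiplication by a random member, on either side, is $\lambda$-expanding on every finite quotient of $\Lambda$. By Kazhdan's property (T) \cite{Lub94}, the twelve elementary matrices with fifteen copies of the identity form a $\lambda_0$-expanding list, for some $\lambda_0<1$. Products of length $\ell$ give a $\lambda_0^\ell$-expanding list of size $27^\ell$ that contains the identity.

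\subsection{Error Correcting Codes}

Let $\col(X)$ and $\row(X)$ be the fractions of nonzero columns and rows of a matrix. The code $C_0\otimes C_0$ is \emph{$\kappa_0$-agreement testable} if, whenever the columns of $X$ and the rows of $Y$ lie in $C_0$, some $w\in C_0\otimes C_0$ satisfies
\begin{equation}\label{eq:agree}
\kappa_0\big(\col(X-w)+\row(Y-w)\big)\le|X-Y| .
\end{equation}

\begin{fact}[\cite{DELLM}]\label{fact}
(i) For every $d_0>7$ there are $\delta_0,\kappa_0>0$ such that, for every large multiple $D$ of $d_0$, some code $C_0\subseteq\F_2^D$ of distance at least $\delta_0$ is defined by $7D/d_0$ checks of weight at most $d_0$ and has a $\kappa_0$-agreement testable square.

(ii) There are absolute constants $K_1,\delta_1>0$ such that for every $d$ one can construct in time $\poly(d)$ a binary linear code $Q_d$ of dimension at least $d$, length at most $K_1d$ and distance at least $\delta_1$. A $\delta_1$ fraction of errors can be corrected in polynomial time. The code has a parity check matrix $H_d$ with $\Theta(d)$ rows and bounded row and column weights, and $\dist(y,Q_d)\le K_1|H_dy|$ for all $y$.
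\end{fact}

Part (i) is Lemma 5.1 of \cite{DELLM}, with the parameters chosen in its proof. Part (ii) is their main construction at a fixed rate (Theorem 4.5, Remark 4.9 and Section 5). Its block lengths grow geometrically, and each vertex test amounts to boundedly many parity checks.

Both parts extend to large alphabets by a standard argument.

\begin{lemma}\label{lem:inter}
Let $\Sigma$ be any $\F_2$-space. For words over $\Sigma$ we have $\dist(y,Q_d\otimes\Sigma)\le(3K_1/\delta_1)|H_dy|$. For matrices over $\Sigma$, \eqref{eq:agree} holds with $\kappa_1=\kappa_0\delta_0/6$ in place of $\kappa_0$.
\end{lemma}
\begin{proof}
For the first claim we may assume $K_1|H_dy|<\delta_1/3$. For each linear functional $\phi$ on $\Sigma$, the word $\phi(y)$ is within $K_1|H_dy|$ of a codeword $c_\phi$. The codeword $c_\phi+c_\psi+c_{\phi+\psi}$ has weight below $\delta_1$, so it vanishes. Hence $c_\phi=\phi(c)$ for some $c\in Q_d\otimes\Sigma$. A random $\phi$ detects a nonzero symbol with probability $1/2$, so $|y-c|\le2K_1|H_dy|$.

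For the second claim, $w=0$ works if $|X-Y|\ge\kappa_0\delta_0/3$. Otherwise take $w_\phi$ from \eqref{eq:agree} for $\phi(X),\phi(Y)$. Then $\col(w_\phi+w_\psi+w_{\phi+\psi})<\delta_0$, so $w_\phi$ is linear in $\phi$. Average over $\phi$ as before.
\end{proof}

\begin{lemma}\label{lem:tensor}
Let $Q=Q_{d_1}\otimes\cdots\otimes Q_{d_m}\otimes\Sigma$, and let $H^{(i)}$ apply $H_{d_i}$ along axis $i$. Then $\dist(y,Q)\le2^{O(m)}\max_i|H^{(i)}y|$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Let $\theta$ be the maximum. Correct every line along axis $1$ by Lemma~\ref{lem:inter}. This gives $y'$ with $|y-y'|=O(\theta)$, and so $|H^{(i)}y'|=O(\theta)$ for all $i$. View $y'$ as an $(m-1)$-dimensional word over $Q_{d_1}\otimes\Sigma$. This multiplies the weights of the syndromes by at most $1/\delta_1$, and distances over the larger alphabet bound those over $\Sigma$. Now use induction.
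\end{proof}

\subsection{Tests}

An \emph{equation} is a nonempty list of binary variables with coefficients in $\F_2$, asserting that the corresponding sum is zero. A variable with coefficient zero still counts as occurring. A \emph{test} $\cE$ is a nonempty list of equations, and its \emph{arity} is the greatest length of an equation. Let $\rej_\cE(z)$ be the fraction of equations that $z$ violates. Let $|z|_\cE$ be the fraction of equations containing a variable on which $z$ is nonzero.

Then $|\cdot|_\cE$ is subadditive and $\rej_\cE(z+e)\le\rej_\cE(z)+|e|_\cE$. If the arity is $q$, then $e$ is nonzero on at most $q\,|e|_\cE\,\#\cE$ of the variables that occur in $\cE$.

To form the \emph{mixture} of $t$ tests, repeat each as often as possible without exceeding the length of the longest, and concatenate. Each test makes up at least a $1/(2t-1)$ fraction of the mixture.

\section{A Tower of Left-Right Cayley Complexes}\label{sec:tower}

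Fix $0<\eps\le1/8$ and choose the following, in order.
\begin{itemize}
\item A $\frac16$-expanding list $\gamma'_1=1,\gamma'_2,\dots,\gamma'_{d'}$. Its size is an absolute constant.
\item The least power of three $d_0\ge14d'/\eps$. This determines $\delta_0,\kappa_0,\kappa_1$.
\item A $\lambda$-expanding list $\gamma_1,\dots,\gamma_D$, with $D$ a large power of three and $\lambda\le\min(\delta_0,\kappa_1)/8$.
\item A code $C_0\subseteq\F_2^D$ from Fact~\ref{fact}(i). Let $H$ consist of a maximal independent set of its checks, say $h_0$ of them. Put $D'=2d'h_0\le\eps D$.
\end{itemize}
In this section and the next, implied constants depend only on $\eps$.

\subsection{One Square}

Let $\Gamma$ be a finite quotient of $\Lambda$, let $E$ be a vector space, and put $\mathcal M=E^\Gamma$. Assume that $\Lambda$ has commuting linear left and right actions on $\mathcal M$ that move fibers to fibers. That is, $(\gamma f)(\gamma g)$ and $(f\gamma)(g\gamma)$ are images of $f(g)$ under invertible linear maps depending only on $\gamma$ and $g$. For a matrix $x$ over $\mathcal M$, let $\supp x=\{g:x(g)\ne0\}$ and let $\mu(x)$ be its density in $\Gamma$. We also write $\mu$ for the density of a set.

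Let $\sG=\operatorname{diag}(\gamma_1,\dots,\gamma_D)$. For $\sigma,\tau\in\{0,1\}$ put
\[ A^\sigma x=H\sG^\sigma x,\qquad xB^\tau=x\sG^\tau H^{\mathsf T}. \]
Let $Ax$ be the vertical stack of the $2d'$ blocks $\gamma'_iA^\sigma x$, and let $xB$ consist of the blocks $xB^\tau\gamma'_i$ side by side. So $A$ turns $D$ rows into $D'$ rows, $B$ does the same for columns, and $(Ax)B=A(xB)$. The shifted copies are there to obtain the factor $1/2$ below, which stops errors from accumulating along the tower.

\begin{lemma}[Error reduction]\label{lem:reduce}
Let $\beta_0=\delta_0^2/(128D)$. If $z$ has $D$ rows and $\mu(z)\le\beta_0$, then $\mu(z)\le\mu(Az)/2$. Moreover, $z$ can be computed from $Az$ by $O(\#\Gamma)$ operations on rows over $E$. The same holds for $B$.
\end{lemma}
\begin{proof}
Take two copies of $\Gamma$, and join $g$ on side $0$ to $\gamma_sg$ on side $1$. Row $s$ of $z(g)$ is nonzero exactly when row $s$ of $(\sG z)(\gamma_sg)$ is. Let $Z_\sigma=\supp\sG^\sigma z$ and $W_\sigma=\supp A^\sigma z\subseteq Z_\sigma$. Each $Z_\sigma$ has density at most $D\beta_0$.

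At a point of $Z_\sigma\setminus W_\sigma$ we see a nonzero matrix with columns in $C_0\otimes E$. So the point has at least $\delta_0D$ edges into $Z_{1-\sigma}$, and \eqref{eq:mix} gives $\mu(Z_\sigma\setminus W_\sigma)\le\mu(Z_{1-\sigma})/16$. Summing over $\sigma$ shows that $\mu(z)\le4\mu(W)$, where $W=W_0\cup W_1$.

Next, $\mu(W)\le1/36$ and $\supp Az=\bigcup_i\gamma'_iW$. The average of the indicators of the sets $\gamma'_iW$ has mean $\mu(W)$, and by \eqref{eq:mix} it has norm at most $\frac13\sqrt{\mu(W)}$. Cauchy--Schwarz gives $\mu(Az)\ge9\mu(W)$, which proves the inequality.

To compute $z$, start from $\tilde z=0$ and alternate between the sides, beginning with $\sigma=1$. Wherever $A^\sigma\tilde z$ differs from $A^\sigma z$, change as few rows of $(\sG^\sigma\tilde z)(g)$ as possible to make them agree. A point stays wrong only if at least $\delta_0D/2$ of its edges lead to wrong points on the other side. By \eqref{eq:mix}, the number of wrong points falls by a factor of $4$ in each round. After two rounds, only neighbors of points changed in the previous round need inspection, so the total work is linear.
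\end{proof}

\begin{lemma}[Filling a square]\label{lem:square}
There is $0<\beta<1$, depending only on $\eps$, with the following property. Let $e$ be a $D'\times D$ matrix and $f$ a $D\times D'$ matrix, with $eB=Af$ and $\mu(e),\mu(f)\le\beta$. Then some $z$ satisfies $Az=e$, $zB=f$ and $\mu(z)\le\mu(e)/2$.
\end{lemma}
\begin{proof}
Think of the entry $x_{st}(g)$ of a $D\times D$ matrix as a label on a square with the four corners $(\gamma_s^\sigma g\gamma_t^\tau,\sigma,\tau)$. These squares form the four-partite left-right Cayley complex. A horizontal edge changes $\tau$ and has type $\sigma$; a vertical edge changes $\sigma$ and has type $\tau$. The \emph{view} of $x$ at the vertex $(g,\sigma,\tau)$ is $(\sG^\sigma x\sG^\tau)(g)$. Up to invertible maps, it lists the labels of the squares at that vertex. Its columns correspond to the horizontal edges there, and its rows to the vertical edges.

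\emph{Local solutions.} Let $e^\sigma,f^\tau$ be the blocks of $e,f$ belonging to $\gamma'_1=1$. Put $e'=e^\sigma\sG^\tau$ and $f'=\sG^\sigma f^\tau$, so that $e'H^{\mathsf T}=Hf'$. If $H_*$ is a right inverse of $H$, then
\[ w=H_*e'+f'H_*^{\mathsf T}-H_*e'H^{\mathsf T}H_*^{\mathsf T} \]
satisfies $Hw=e'$ and $wH^{\mathsf T}=f'$. Hence $z^{\sigma\tau}=\sG^{-\sigma}w\sG^{-\tau}$ has $\mu(z^{\sigma\tau})=O(\beta)$ and
\begin{equation}\label{eq:local}
A^\sigma z^{\sigma\tau}=e^\sigma,\qquad z^{\sigma\tau}B^\tau=f^\tau .
\end{equation}

\emph{Local correction.} Put $X^\sigma=z^{\sigma0}+z^{\sigma1}$ and $Y^\tau=z^{0\tau}+z^{1\tau}$. Call a horizontal edge of type $\sigma$ \emph{disputed} if $X^\sigma$ is nonzero on one of its squares. Define disputed vertical edges using $Y^\tau$. There are $O(\beta\,\#\Gamma)$ disputed edges.

Adding an element of $C_0\otimes C_0\otimes E$ to the view of $z^{\sigma\tau}$ at a vertex $(g,\sigma,\tau)$ preserves \eqref{eq:local}, and affects only the disputes at that vertex. Make such changes as long as one of them reduces the number of disputed edges. At most $O(\beta\,\#\Gamma)$ changes are made, so $\mu(z^{\sigma\tau})=O(\beta)$ still holds.

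\emph{No dispute survives.} At $v=(g,\sigma,\tau)$, let $X_v,Y_v$ be the views of $X^\sigma,Y^\tau$. By \eqref{eq:local}, the columns of $X_v$ and the rows of $Y_v$ lie in $C_0\otimes E$. Put $\phi(v)=\col(X_v)$ and $\psi(v)=\row(Y_v)$. Since no change helps, Lemma~\ref{lem:inter} gives $\kappa_1(\phi+\psi)(v)\le|X_v+Y_v|$.

Now $X^\sigma+Y^\tau=X^{1-\sigma}+Y^{1-\tau}$. So a square on which $X_v+Y_v$ is nonzero has a dispute on one of its two edges away from $v$. Writing $M_{\rm v},M_{\rm h}$ for averaging over vertical and horizontal neighbors, we get
\[ \kappa_1(\phi+\psi)\le M_{\rm v}\phi+M_{\rm h}\psi . \]
In each of the four copies of $\Gamma$, the supports of $\phi,\psi$ have density $O(\beta)$. For small $\beta$, \eqref{eq:mix} gives
\[ \kappa_1\|\phi+\psi\|\le\tfrac{\kappa_1}4\big(\|\phi\|+\|\psi\|\big)\le\tfrac{\kappa_1}2\|\phi+\psi\| . \]
Thus $\phi=\psi=0$, and the four matrices $z^{\sigma\tau}$ equal a single $z$.

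\emph{The remaining blocks.} We have $(e-Az)B^\tau=A(f^\tau-zB^\tau)=0$ for both $\tau$, so $(e-Az)B=0$. As $\mu(e-Az)=O(\beta)$, Lemma~\ref{lem:reduce} gives $e=Az$. Then $A(f-zB)=0$, and likewise $f=zB$. The same lemma bounds $\mu(z)$.
\end{proof}

\subsection{The Tower}

For a prime $p\equiv1\pmod 3$, let $\zeta\in\F_p^*$ and $\omega\in\F^*$ have order three. Define the twisted group algebra
\[ R(p)=\F[SL_3(p)]\big/\big([\zeta I]-\omega\big). \]
Coset representatives for $PSL_3(p)$ give a basis, which we call the \emph{group basis}. Multiplication by a group element, on either side, permutes this basis up to scalars.

The cyclic permutation matrix $g_1$ and the matrix $g_2=\operatorname{diag}(1,\zeta,\zeta^2)$ lie in $SL_3(p)$. In $R(p)$ they satisfy $g_1^3=g_2^3=1$ and $g_2g_1=\omega g_1g_2$. These relations present $M_3(\F)$: they leave nine monomials, and the analogous matrices over $\F$ satisfy them and generate $M_3(\F)$. So $R(p)$ contains $3\times3$ matrix units with $e_{11}+e_{22}+e_{33}=1$. Therefore
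\[ R(p)\cong M_3\big(e_{11}R(p)e_{11}\big). \]

Fix integers $3\le J<k$. For $1\le m\le k$ let $t_m=\lceil\sqrt m\,\rceil$ and $D_m=D^{t_m}$. We define algebras $R_m\cong M_{D_m}(S_m)$, each with a homomorphism from $\Lambda$ to its units.
\begin{itemize}
\item For $m\le J$, let $R_m=M_{D_m}(\F)$, with $\Lambda$ mapped to the identity.
\item For $m>J$, take the next $\log_3D_m$ unused primes $p\equiv1\pmod3$. Let $R_m=\bigotimes_pR(p)$ and $G_m=\prod_pPSL_3(p)$.
\end{itemize}
The primes in $R_m$ have size $\poly(m)$, so $\dim R_m\le2^{O(m)}$. To tune the block length, we allow one more unused prime $p^*\le2^{O(k)}$ in $R_k$ and $G_k$. Its algebra is absorbed into $S_k$. Put $n=\prod_m\dim R_m$. For $m\ge J$, the group $\Gamma_m=G_{m+1}\times\cdots\times G_k$ is a quotient of $\Lambda$, by the Chinese remainder theorem.

Write the row index of $R_m$ as $t_m$ digits from $[D]$, and likewise the column index. Number all row digits $1,\dots,T$ in order, where $T=\sum_mt_m$, and do the same for the column digits. Let $m(j)$ be the factor containing digit $j$, and put $m(T+1)=k$.

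For $0\le j,l\le T$, obtain $\mathcal U_{j,l}$ from $R_1\otimes\cdots\otimes R_k$ by letting the first $j$ row digits and the first $l$ column digits range over $[D']$ instead of $[D]$. It is a tensor product of spaces of rectangular matrices over the $S_m$, and
\[ \dim\mathcal U_{j,l}\le\eps^{j+l}n . \]

Let $A_j:\mathcal U_{j-1,l}\to\mathcal U_{j,l}$ be the map $A$, applied to row digit $j$, with $\Lambda$ acting by left multiplication on all factors after $m(j)$. This makes sense because the row indices of those factors are not yet compressed. Define $B_l$ symmetrically, using columns and right multiplication. Each $A_j$ commutes with each $B_l$, by associativity of matrix multiplication. A family $u_{j,l}\in\mathcal U_{j,l}$ is \emph{consistent} if $u_{j,l}=A_j\cdots A_1u_{0,0}B_1\cdots B_l$ for all $j,l$.

The \emph{level} of the node $(j,l)$ is $m=\max\{J,m(j+1),m(l+1)\}$. The factors after $m$ are intact. Using their group bases, we view $u\in\mathcal U_{j,l}$ as a function on $\Gamma_m$ with values in the first $m$ factors. Let $\mu_m(u)$ be the density of its support. Note that $\mu_m\le\mu_{m+1}$.

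For $j,l<T$, arrange $u$ as a matrix according to row digit $j+1$ and column digit $l+1$. Then $A_{j+1}$ and $B_{l+1}$ are exactly the maps $A$ and $B$ of the previous subsection, with $\Gamma=\Gamma_m$.

Given any family $\tilde u_{j,l}$, define the \emph{defect} of a node of level $m$ by
\[ \Delta_{j,l}=\max\big\{\mu_m(A_{j+1}\tilde u_{j,l}-\tilde u_{j+1,l}),\ \mu_m(\tilde u_{j,l}B_{l+1}-\tilde u_{j,l+1})\big\}, \]
where a term with an index above $T$ is read as zero.

\begin{proposition}\label{prop:array}
If all defects are at most $\beta/2$, there is a consistent family such that, at each node $(j,l)$ of level $m$,
\[ \mu_m(\tilde u_{j,l}-u_{j,l})\le\Delta^*_{j,l}:=\max_{j'\ge j,\ l'\ge l}\Delta_{j',l'} . \]
\end{proposition}
\begin{proof}
Nodes with $j=T$ or $l=T$ have level $k$. Since $\Gamma_k$ is trivial, their defects are zero, and we keep $u_{j,l}=\tilde u_{j,l}$. Proceed by downward induction on $j+l$. Put
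\[ e=A_{j+1}\tilde u_{j,l}-u_{j+1,l},\qquad f=\tilde u_{j,l}B_{l+1}-u_{j,l+1}. \]
By induction $u_{j+1,l}B_{l+1}=u_{j+1,l+1}=A_{j+1}u_{j,l+1}$, so $eB_{l+1}=A_{j+1}f$. Also $\mu_m(e),\mu_m(f)\le2\Delta^*_{j,l}\le\beta$. Take $z$ from Lemma~\ref{lem:square} and set $u_{j,l}=\tilde u_{j,l}-z$.
\end{proof}

\section{A Graded Code on the Tower}

We next turn the tower into a binary code that is testable if deep levels may be given large weights.

\begin{definition}
Let $a\ge1$ be an integer and let $K\ge1$. An \emph{$(a,K)$-graded code} is a linear code $C\subseteq\F_2^V$, with $V=V_J\sqcup\cdots\sqcup V_k$, together with tests $\cE_J,\dots,\cE_k$ satisfied by all codewords. The test $\cE_m$ involves only $V_{\ge m}$, contains every variable of $V_m$, and has arity at most $4$ if $m>J$. We require the following.
\begin{itemize}
\item[(G1)] $\#\cE_m\le2^{am-m^{3/2}}n$ for $m>J$.
\item[(G2)] If $m<s$ and $e$ is supported on $V_{\ge s}$, then $|e|_{\cE_m}\le2^{as}|e|_{\cE_s}$.
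\item[(G3)] Put $\Theta_m(z)=K\sum_{s\ge m}2^{as}\rej_{\cE_s}(z)$. If $\Theta_J(z)<1$, then some $c\in C$ has $|z-c|_{\cE_m}\le\Theta_m(z)$ for all $m$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:base}
There is $a_0=a_0(\eps)$ such that for each $J\ge3$ there is $K$ with the following property. For every $k>J$ one can construct in time $\poly(n)$ an $(a_0,K)$-graded code of dimension $2n$ such that:
\begin{enumerate}
\item[(i)] $\#V_J\le2(1+3\eps)n$, the arity of $\cE_J$ is at most $2d_0+1$, $\#\cE_J\le Kn$, and $\#\cE_{J+1}\ge n/K$.
\item[(ii)] The code is encoded by an XOR circuit of size at most $Kn$ and depth at most $K\log n$.
\item[(iii)] The message of a codeword $c$ can be found in time at most $Kn$, given $c|_{V_J}$ with at most $n/K$ errors and, for each $m>J$, a word $z^m$ with $|z^m-c|_{\cE_m}\le2^{-a_0m}/K$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition.

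\subsection{The Code}

An \emph{array of level $m$} is an element $u\in E_1\otimes\cdots\otimes E_m\otimes R_{m+1}\otimes\cdots\otimes R_k$, where the $E_i$ are $\F$-spaces with $\dim E_i\le\dim R_i$. Fix bases, using matrix entries for $i\le J$ and the group basis for each intact $R_i$ with $i>J$.

If $m=J$, put $\hat u=u$. If $m>J$, obtain $\hat u$ by applying a systematic linear encoder $E_i\to Q_{\dim E_i}\otimes\F$ along each axis $i\le m$. This multiplies the length by at most $K_1^m$, and
\begin{equation}\label{eq:sym}
\delta_1^m\,\mu_m(u)\le|\hat u|\le\mu_m(u).
\end{equation}

Consider a node $(j,l)$ of level $m>J$. The map $A_{j+1}$ is a sum of $O(1)$ terms. Each term applies a scalar matrix to one factor and multiplies the later factors by an element of $\Lambda$. The same holds for $B_{l+1}$. So each of these maps is computed by a program of $O(m)$ \emph{instructions} of four kinds:
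\begin{enumerate}
\item apply a linear map along one of the first $m$ axes;
\item multiply $R_{m+1}\otimes\cdots\otimes R_k$ by an element of $\Lambda$;
\item add $O(1)$ arrays;
\item regard an array of level $m$ as one of level $m+1$.
\end{enumerate}
The last kind is used only at the end, when the target node has level $m+1$. For each instruction $u'=Pu$ there is a matrix $\hat P$, with $2^{O(m)}$ nonzero entries per row and column, such that $\widehat{Pu}=\hat P\hat u$ for all $u$. For the first kind, $\hat P$ reads the systematic part of each line, applies the map and re-encodes. For the fourth, it encodes along axis $m+1$.

The message is $u_{0,0}\in\F^n$. The codeword lists $\hat u$ for every $u$ in the resulting consistent family, and for every intermediate result of these programs. Elements of $\F$ are written as two bits. The positions holding one $\hat u$ form a \emph{register}, and $V_m$ contains the registers of level $m$.

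For each register $y$ of level $m>J$ we use the following lists of binary equations:
\begin{itemize}
\item one equation $0\cdot y_v=0$ for each bit $v$;
\item $H^{(i)}y=0$, for each $i\le m$;
\item $\Pi^{(i)}y=y$, for each $i\le m$, where $\Pi^{(i)}$ re-encodes each line along axis $i$ from its systematic part.
\end{itemize}
For each instruction with inputs of level $m$ we add the list $y'=\hat Py$.

Pad the equations of each list to a common length $w\le2^{O(m)}$. Replace an equation $\xi_1+\dots+\xi_w=0$ by the chain $s_1=\xi_1$, $s_i=s_{i-1}+\xi_i$, $s_w=0$. The partial sums $s_i$ become additional bits of the codeword, placed in $V_m$. Let $\cE_m$ be the mixture of the resulting $\poly(m)$ lists.

The test $\cE_J$ is a mixture of two kinds of lists. We take the trivial list for each register of level $J$. For each node of level $J$ we also take $u_{j+1,l}=A_{j+1}u_{j,l}$ and $u_{j,l+1}=u_{j,l}B_{l+1}$, written bit by bit. A target of level $J+1$ is read from its systematic positions. Each entry of $A_{j+1}u_{j,l}$ or $u_{j,l}B_{l+1}$ is a combination of at most $d_0$ entries of $u_{j,l}$, so the arity is at most $2d_0+1$. Since $\sum_{j,l}\eps^{j+l}\le1+3\eps$, part (i) follows.

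\subsection{Properties of The Code}

\paragraph{Size and smoothness.}
A node of level $m>J$ has $\max(j,l)\ge t_1+\dots+t_{m-1}\ge\frac23(m-1)^{3/2}$. As $\eps\le1/8$, its space has dimension at most $2^{-m^{3/2}}n$. This gives (G1).

Before splitting, each list of level $m>J$ has length within a factor $2^{O(m)}$ of every register it reads, and uses each bit $2^{O(m)}$ times. So the fraction of its equations touched by $e$ is at most $2^{O(m)}$ times the largest relative weight of $e$ in those registers. The same bound holds for the way $\cE_J$ reads registers of level $J+1$. Conversely, the trivial lists show that the relative weight of $e$ in a register of level $s$ is at most $\poly(s)|e|_{\cE_s}$. Since $\cE_m$ reads only $V_m$ and registers of level $m+1$, (G2) follows.

\paragraph{Soundness.}
Fix a word $z$ and put $\rho_m=\rej_{\cE_m}(z)$, with $\rho_{k+1}=0$. For $m>J$, each unsplit list of level $m$ has at most a $2^{O(m)}\rho_m$ fraction of violated equations.

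We claim that each register $y$ of level $m>J$ is within $2^{O(m)}\rho_m$ of the encoding of some array $\tilde u$. Apply Lemma~\ref{lem:tensor} at every point of $\Gamma_m$. This gives $y'$ within that distance, all of whose symbols are in the tensor code. The symbols of $\Pi^{(i)}y'-y'$ are also in the tensor code, and this word has weight at most $2^{O(m)}\rho_m$. Hence these words vanish for all $i$ outside a $2^{O(m)}\rho_m$ fraction of $\Gamma_m$. A symbol fixed by every $\Pi^{(i)}$ is an encoding. Replacing the other symbols by zero proves the claim. At level $J$, let $\tilde u$ be the register itself.

For an instruction at level $m>J$, the encoding of $\tilde u'-P\tilde u$ therefore has weight at most $2^{O(m)}(\rho_m+\rho_{m+1})$. By \eqref{eq:sym}, the same bound holds for $\mu_m(\tilde u'-P\tilde u)$. Instructions do not enlarge supports in $\Gamma_m$, except by taking unions. So each node of level $m>J$ has defect at most $2^{O(m)}(\rho_m+\rho_{m+1})$. A node of level $J$ has defect at most $K'(\rho_J+\rho_{J+1})$, where $K'$ depends on $J$ and $\eps$.

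For suitable $a_0$ and $K$, the hypothesis $\Theta_J(z)<1$ thus allows us to apply Proposition~\ref{prop:array}. Let $c$ be the codeword of the consistent family it provides. Each register of level $m>J$, including the intermediate ones, is within $\sum_{s\ge m}2^{O(s)}\rho_s$ of its value in $c$. At level $J$ there is an additional term $K'(\rho_J+\rho_{J+1})$. A partial sum can be wrong only if its chain has a wrong register bit or a violated equation. Combining these bounds with those of the previous paragraph gives (G3).

\paragraph{Encoding.}
Compute the nodes $(l,l)$ in order, each by one left and one right step. From $(l,l)$ compute $(j,l)$ for $j>l$ by left steps, and $(l,j)$ by right steps. In this order $\Lambda$ acts only on intact factors, where it permutes the group basis up to scalars. So each step has constant depth, apart from one change of basis when a factor is first compressed. The depth so far is $O(T+\sum_m\log\dim R_m)=O(\log n)$.

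Each register is then obtained from nodes by $O(1)$ linear maps per axis, together with permutations, scalings and additions. This again takes depth $O(\log n)$, as do the partial sums. At level $m$, every bit costs $2^{O(m)}$ gates. The total size is linear because $\sum_m2^{O(m)-m^{3/2}}$ converges. This proves (ii).

\paragraph{Decoding.}
We use only the nodes $(j,0)$. Decode each symbol of their registers one axis at a time, using Fact~\ref{fact}(ii) on each of the two bit planes. After pass $i$, the fraction of wrong $i$-dimensional slabs is at most $1/\delta_1$ times the fraction of wrong $(i-1)$-dimensional slabs before it. Under the hypothesis of (iii), we thus obtain arrays with $\mu_m(\tilde u_{j,0}-u_{j,0})\le\beta_0$. In particular $\tilde u_{T,0}=u_{T,0}$.

For $j=T-1,\dots,0$ we now know $A_{j+1}(\tilde u_{j,0}-u_{j,0})=A_{j+1}\tilde u_{j,0}-u_{j+1,0}$, and Lemma~\ref{lem:reduce} recovers $u_{j,0}$. The cost is again $2^{O(m)}$ per bit of level $m$. This completes the proof of Proposition~\ref{prop:base}.\hfill$\square$

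\section{Proof of the Main Theorems}\label{sec:main}

The remaining ingredient is the following proposition, which we prove in Section~\ref{sec:amp}.

\begin{proposition}\label{prop:amp}
There are absolute constants $b\in\mathbb N$ and $c_0>0$ with the following property. Let $C$ be an $(a,K)$-graded code, and let $J<J'\le k$ satisfy $\sqrt{J'}\ge ba$. In polynomial time one can construct a $(ba,K)$-graded code $C'$, with tests $\cE'_m$, whose codewords are those of $C$ extended by new bits. The variables and tests of the levels below $J'$ are unchanged. Moreover:
\begin{enumerate}
\item[(i)] The new bits come in $O(ak)$ layers, and each is a sum of $O(1)$ earlier bits.
\item[(ii)] For every word $z$ on the variables of $C'$ there is a word $\tilde z$ on the variables of $C$ that agrees with $z$ below level $J'$ and satisfies
\[ \sum_m2^{am}\rej_{\cE_m}(\tilde z)\le2^{baJ'}\max_{m\le J'}\rej_{\cE'_m}(z). \]
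\item[(iii)] There is a set $U$ of at least $\#\cE_{J'}$ new bits of level $J'$ with the following property. Given the extension of $c\in C$ on $U$, with a fraction $\eta\le c_0$ of errors, one can compute words $z^m$ with $|z^m-c|_{\cE_m}\le2^{-3a(m-J')}\eta$ for all $m\ge J'$. This takes time $O(\sum_{m\ge J'}\#\cE'_m)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eps=(1-r)/8$ and $a_i=b^ia_0$. Let $J_1=J+1$ and $J_{i+1}=\lceil J_i^{5/4}\rceil$. This sequence grows doubly exponentially, so we can fix $J$ such that
\begin{equation}\label{eq:J}
J_i^{1/4}\ge16a_{i+1}\quad\text{for all }i\ge1,\qquad\text{and}\qquad 4\sum_{m>J}2^{-m^{3/2}/2}\le\eps .
\end{equation}
From now on constants may depend on $r$.

Let $C^0$ be the code of Proposition~\ref{prop:base}, and let $I$ be the last index with $J_I\le k$. For $1\le i\le I$, obtain $C^i$ from $C^{i-1}$ by Proposition~\ref{prop:amp} with $J'=J_i$. It is $(a_i,K)$-graded. Our code is $C^I$, and we write $V_m,\cE_m$ for its variables and tests. Below level $J_{i+1}$ these coincide with those of $C^i$.

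\emph{Rate and encoding.} For $J_i\le m<J_{i+1}$, apply (G1) to $C^i$ and use \eqref{eq:J}. This gives
\begin{equation}\label{eq:size}
\#V_m\le4\,\#\cE_m\le4\cdot2^{-m^{3/2}/2}n\qquad(m>J).
\end{equation}
So the code has dimension $2n$ and length at most $2(1+4\eps)n$. The new bits cost $O(n)$ gates. They add depth $O(a_Ik)=O(k^{5/4})$, which is $O(\log n)$ because $\log n\ge T=\Omega(k^{3/2})$.

\emph{Decoding and distance.} Let $U\subseteq V_{J+1}$ come from the first application of Proposition~\ref{prop:amp}. It has at least $n/K$ bits. Combining part (iii) of that proposition with Proposition~\ref{prop:base}(iii) gives a linear-time decoder. It reads only $V_J\cup U$ and corrects $\eta_0n$ errors, for a constant $\eta_0>0$. In particular, distinct codewords differ in more than $\eta_0n$ positions of $V_J\cup V_{J+1}$.

\emph{Testing.} The tester picks a level $m$, each with probability at least $2^{-m}$, and checks a random equation of $\cE_m$. It reads at most $q=2d_0+1=O(1/(1-r))$ bits, with an absolute implied constant.

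Suppose it rejects $z$ with probability $\rho$, so that $\rej_{\cE_m}(z)\le2^m\rho$. For each $1\le i\le I$ there is a word $\tilde z$ on the variables of $C^i$ that agrees with $z$ below level $J_{i+1}$ and satisfies, in $C^i$,
\[ \Theta_J(\tilde z)\le K2^{(a_{i+1}+1)J_{i+1}}\rho\le\theta_i:=K2^{J_i^{3/2}/4}\rho . \]
For $i<I$ this is Proposition~\ref{prop:amp}(ii). For $i=I$ take $\tilde z=z$. The second inequality uses \eqref{eq:J}.

If $\theta_i<1$, then (G3) gives a codeword $c^i\in C^i$ that differs from $z$ in at most $q\theta_i\,\#\cE_m$ positions of $V_m$, for every $m<J_{i+1}$. This includes $m=J$ and $m=J+1$. By the distance bound, there is a constant $0<\theta_*<1$ such that all $c^i$ with $\theta_i<\theta_*$ encode the same message.

If $\theta_1\ge\theta_*$, then $\rho=\Omega(1)$ and we are done. Otherwise let $c\in C^I$ encode that message. For $J_i\le m<J_{i+1}$, the words $z$ and $c$ differ in at most $(q\theta_i/\theta_*)\,\#\cE_m$ positions of $V_m$. We have just seen this when $\theta_i<\theta_*$, and it is trivial otherwise. On $V_J$ they differ in $O(\rho n)$ positions. By \eqref{eq:size}, the total number of differences is
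\[ O(\rho n)\Big(1+\sum_{i\ge1}2^{J_i^{3/2}/4}\cdot2^{-J_i^{3/2}/2}\Big)=O(\rho n). \]

\emph{All lengths.} Raising $k$ by one multiplies $n$ by at most $2^{O(k)}$. The extra prime multiplies it by $\#PSL_3(p^*)\sim(p^*)^8/3$. By the prime number theorem for progressions, for each large $N$ we can therefore choose $k$ and $p^*$ with $N/(1+5\eps)\le2n\le N/(1+4\eps)$. Pad the code with zeros to length $N$, and let the tester check a random padding bit with probability $1/2$. The rate is at least $1-5\eps\ge r$. Every step of the construction takes time $\poly(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
We follow \cite{GKORS18}, combining the methods of \cite{AEL95} and \cite{Tho83}. Choose $\xi>0$ and a rational $r'$ with $r'(1-\xi)\ge r$ and $r'+h(\delta)+3\xi<1$. Let $\delta'$ be the distance in Theorem~\ref{thm:main} at rate $1-\xi$. Take a $d$-regular bipartite graph on $N'+N'$ vertices with normalized second singular value at most $\xi\sqrt{\delta'}$. Here $d>2/\xi$ is a constant and $r'd$ is an integer. Put $w=d\lceil\log_2d\rceil$ and $N=wN'$.

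Cut a codeword of $C_{r'N}$ into $N'$ blocks, one for each left vertex. Encode each block by a Reed--Solomon code of length $d$ and rate $r'$, and send the symbols along the edges. Each right vertex receives $w$ bits. Multiply them by an independent random element of $\F_{2^w}^*$.

By the expander mixing lemma, a nonzero codeword is nonzero on at least $(1-r'-\xi)N'$ right blocks. By the Singleton bound, at most $2^{wy-(1-r'-\xi)N+w}$ nonzero codewords are supported on a given set of $y$ blocks. A codeword with exactly this support becomes uniformly distributed over at least $2^{(w-1)y}$ words. So the expected number of nonzero codewords of weight at most $\delta N$ is at most
\[ 2^{(h(\delta)-1+r'+\xi)N+2N'+w}\le2^{-\xi N+w}. \]

The linear map $\Phi$ just described has a left inverse $\Psi$, and both have bounded row and column weights. To test $z$, check a random coordinate of $z=\Phi\Psi z$ with probability $1/2$, and otherwise test $\Psi z$. This is sound because $\dist(z,\Phi C_{r'N})\le|z-\Phi\Psi z|+O(\dist(\Psi z,C_{r'N}))$. Applying $\Phi$ takes linear size and constant depth. To decode $z$, decode $\Psi z$.
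\end{proof}

\section{Gap Amplification for Graded Codes}\label{sec:amp}

It remains to prove Proposition~\ref{prop:amp}. Implied constants in this section are absolute.

\subsection{One Round}

We need a linear form of Dinur's amplification step \cite{Din07} with some additional properties, so we include a proof.

\begin{lemma}\label{lem:round}
There are absolute constants $c_0,L>0$ with the following property. From a test $\cS$ of arity at most $4$ on variables $x$, one can construct in polynomial time a set $U$ of new variables $y$, a linear map $\pi$ into $\F_2^U$, and a test $\cT$ of arity at most $4$ on $(x,y)$ that contains all of $U$. There is also a map $\dec$, computable in time $O(\#\cS)$, from values of $y$ to values of the variables of $\cS$. Writing $\rho=\rej_\cT(x,y)$, we have:
\begin{enumerate}
\item[(a)] $\#\cS\le\#U$ and $\#\cT\le L\,\#\cS$. Each bit of $\pi x$ is a sum of at most $L$ bits of $x$. If $x$ satisfies $\cS$, then $(x,\pi x)$ satisfies $\cT$.
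\item[(b)] $|y|/5\le|(x,y)|_\cT\le L(|x|_\cS+\rho)$, and $|(x,0)|_\cT\le|x|_\cS$.
\item[(c)] $|x-\dec y|_\cS\le L\rho$. If $\rho\le c_0$, then $\rej_\cS(\dec y)\le\rho/6$.
\item[(d)] If $|y-\pi x|\le c_0$, then $|x-\dec y|_\cS\le|y-\pi x|/30$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The graph.} Pad every equation to four slots. The vertices of our graph are the equations, and a label assigns bits to the four slots of a vertex. For each variable, place a bounded-degree edge expander on the slots where it occurs. Each of its edges joins two vertices and demands that the two slots be equal. Add an expander on all the vertices, and loops, to get a regular graph of constant degree that is $\lambda_1$-expanding for an absolute $\lambda_1<1$. Every edge also demands that both its endpoints satisfy their own equations.

Suppose a labeling violates a fraction $\alpha$ of the edges, and give each variable the majority value of its slots. By edge expansion only an $O(\alpha)$ fraction of slots are in a minority. So this assignment violates an $O(\alpha)$ fraction of $\cS$.

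\emph{The test.} Let $t$ be a large constant. For a vertex $v$, let $o_v(x)\in\F_2^\ell$ list the four slot values at the end of each walk of length at most $3t$ from $v$. Put $(\pi x)(v,\phi)=\langle\phi,o_v(x)\rangle$ for $\phi\in\F_2^\ell$. The test $\cT$ is the mixture of three lists, each ranging over all the random choices indicated.
\begin{enumerate}
\item For random $v,\phi,\psi$, check $y(v,\phi)+y(v,\psi)+y(v,\phi+\psi)=0$.
\item For a random $v$ and a random unit vector $e_i$, check $y(v,e_i)=o_v(x)_i$.
\item Choose $i,i'$ uniformly in $[2t]$, and a stationary walk $v_{-i},\dots,v_{t+i'}$ with ends $v,v'$. For $0\le s<t$, the edge $(v_s,v_{s+1})$ imposes linear conditions on the opinion of $v$ about $v_s$ and the opinion of $v'$ about $v_{s+1}$, both taken along the walk. A random linear combination of all these conditions has the form $\langle\phi,o_v\rangle+\langle\phi',o_{v'}\rangle=0$. For random $\psi,\psi'$, check
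\[ y(v,\psi)+y(v,\psi+\phi)+y(v',\psi')+y(v',\psi'+\phi')=0 . \]
\end{enumerate}
Part (a) is clear.

To define $\dec y$, let $\tilde o_v$ represent the linear function nearest to $y(v,\cdot)$. Label each vertex by the most likely opinion about it held by the end of a random walk from it, of length uniform in $(t,2t]$. Then take majorities as above.

\emph{Amplification.} Let $\alpha$ be the fraction of edges violated by this labeling. In the walk of list 3, let $Z$ count the $s$ for which $(v_s,v_{s+1})$ is violated and both opinions, read from $\tilde o_v$ and $\tilde o_{v'}$, equal the labels. Given the edge, its distances to the two ends are independent. Each lies in $(t,2t]$ with probability $1/2$, and is then uniform there. There are $16$ labels, so $\mathbb E Z\ge t\alpha/32^2$.

Two edges $j$ steps apart are both violated with probability at most $\alpha^2+\lambda_1^{j-1}\alpha$. Hence $\mathbb E Z^2=O(t\alpha(1+t\alpha))$, and
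\[ \Pr[Z>0]=\Omega\big(t\alpha/(1+t\alpha)\big). \]

The linearity test rejects a function with probability at least its distance from the linear functions \cite{BCHKS96}. So the blocks $y(v,\cdot)$ are at average distance $O(\rho)$ from those defined by $\tilde o_v$. When $Z>0$, the random combination fails for $\tilde o_v,\tilde o_{v'}$ with probability $1/2$. Each of the four queries is uniformly distributed, and therefore $\Pr[Z>0]=O(\rho)$. None of these constants depends on $t$. For small $c_0$, the bound $\rho\le c_0$ now gives $\alpha=O(\rho/t)$. Taking $t$ large proves the second part of (c).

\emph{Error bounds.} Let $\nu$ be the fraction of $v$ with $\tilde o_v\ne o_v(x)$. A label differs from the one induced by $x$ only if at least half of its walks end at such a $v$. A variable is decoded wrongly only if at least half of its slots are wrong. By \eqref{eq:mix},
\begin{equation}\label{eq:dec}
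|x-\dec y|_\cS\le32\,(\lambda_1^t+\sqrt\nu)^2\,\nu .
\end{equation}
Since $\nu\le4|y-\pi x|$, part (d) follows for large $t$ and small $c_0$. Now fix $t$.

A block $y(v,\cdot)$ that differs from $(\pi x)(v,\cdot)$ violates one of its equations in list 1 or 2. So only an $O(\rho)$ fraction of blocks differ, and \eqref{eq:dec} gives the first part of (c). At most an $O(|x|_\cS)$ fraction of the blocks of $\pi x$ are nonzero. An equation of $\cT$ reads at most two blocks, each uniformly distributed, and at most one old variable, taken from a uniformly distributed equation of $\cS$. This gives the upper bounds in (b). The lower bound comes from list 1.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:amp}}

We use $3a$ rounds for each level. For $3aJ'\le\tau<3a(k+1)$, put $m_\tau=\lfloor\tau/3a\rfloor$. Working downwards in $\tau$, let $\cS_\tau$ be the mixture of $\cE_{m_\tau}$ and $\cT_{\tau+1}$, omitting the latter for the largest $\tau$. Apply Lemma~\ref{lem:round} to $\cS_\tau$ to get $\cT_\tau$ and $U_\tau$. Extend each codeword by the corresponding map $\pi$, and put $U_\tau$ in level $m_\tau$.

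For $m\ge J'$, let $\cE'_m$ be the mixture of $\cE_m$ and the tests $\cT_\tau$ with $m_\tau=m$. Each has share at least $1/(6a+1)$. Part (i) is immediate. We check the three axioms and then parts (ii) and (iii), taking $b$ large enough for each.

\paragraph{(G1).}
We have $\#\cT_\tau\le2L\max(\#\cE_{m_\tau},\#\cT_{\tau+1})$. So for $m\ge J'$,
\[ \#\cE'_m\le\max_{s\ge m}2^{O(as)}\#\cE_s\le\max_{s\ge m}2^{bas-s^{3/2}}n . \]
The last maximum is attained at $s=m$, because $\sqrt{J'}\ge ba$.

\paragraph{(G2).}
Let $e$ be supported on levels $\ge s$. For $m_\tau<s$ it vanishes on $U_\tau$, so (b) gives $|e|_{\cT_\tau}\le\max(|e|_{\cE_{m_\tau}},|e|_{\cT_{\tau+1}})$. Iterate this and use (G2) for $C$. For $m<s$ we get $|e|_{\cE'_m}\le(6a+1)2^{as}|e|_{\cE'_s}$.

\paragraph{(G3).}
Write $\Theta'_m$ for the sums belonging to $C'$. They dominate the $\Theta_m$. If $\Theta'_J(z)<1$, take $c$ from (G3) for $C$, extend it, and let $e$ be its difference from $z$. By (b),
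\[ |e|_{\cT_\tau}\le L\big(|e|_{\cE_{m_\tau}}+|e|_{\cT_{\tau+1}}+\rej_{\cT_\tau}(z)\big). \]
Unrolling this for $m=m_\tau$ gives
\[ |e|_{\cT_\tau}\le\sum_{s\ge m}2^{O(as)}\big(\Theta_s(z)+\rej_{\cE'_s}(z)\big)\le\Theta'_m(z). \]
The last step uses the fact that $\Theta_s$ involves only levels $\ge s$. Also $|e|_{\cE_m}\le\Theta_m(z)$, so (G3) holds.

\paragraph{Part (ii).}
Let $\rho=\max_{m\le J'}\rej_{\cE'_m}(z)$ and $\tau_0=3aJ'$. Then $\rho_0:=\rej_{\cT_{\tau_0}}(z)\le(6a+1)\rho$. If $\rho_0>c_0$, obtain $\tilde z$ by setting all levels $\ge J'$ to zero. The required sum is then at most $2^{aJ'}\le2^{baJ'}\rho$.

Otherwise, for $\tau=\tau_0,\tau_0+1,\dots$, overwrite the variables of $\cS_\tau$ by $\dec$ of the current values on $U_\tau$. Each of the two components of $\cS_\tau$ has share at least $1/3$. By (c) and induction, just after round $\tau$ both are violated with probability at most $2^{-(\tau-\tau_0+1)}\rho_0$. Let $\tilde z$ be the final assignment to the old variables.

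At the end of the rounds of level $s$, the test $\cE_s$ is violated with probability at most $\rho_s:=2^{-3a(s-J')}\rho_0$. The total change $e_s$ that these rounds make to the old variables is supported on $V_{\ge s}$. By (c) it has $|e_s|_{\cE_s}\le6L\rho_s$. By (G2), it raises the rejection probability of each $\cE_m$ with $m<s$ by at most $6L2^{as}\rho_s$. Therefore
\[ \sum_m2^{am}\rej_{\cE_m}(\tilde z)\le2^{aJ'}\rho+\sum_{s\ge J'}\big(2^{as}+6L2^{2as}\big)\rho_s\le2^{baJ'}\rho . \]

\paragraph{Part (iii).}
Take $U=U_{\tau_0}$, and again apply $\dec$ round by round. Suppose the current estimate on $U_\tau$ has a fraction $\eta_\tau\le c_0$ of errors. By (d), the error of the decoded word is at most $\eta_\tau/10$ in both $|\cdot|_{\cE_{m_\tau}}$ and $|\cdot|_{\cT_{\tau+1}}$. By (b), $\eta_{\tau+1}\le\eta_\tau/2$. Let $z^m$ be the word decoded in round $3am$. The total time is $O(\sum_\tau\#\cS_\tau)=O(\sum_{m\ge J'}\#\cE'_m)$.\hfill$\square$

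\end{document}
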